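\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M_\Lambda}
\newcommand{\D}{\mathcal D}
\newcommand{\del}{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1 :}}{\hfill$\Box$\medskip}

\begin{document}
\title{Constant scalar curvature metrics with prescribed Delaunay ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study complete metrics of constant positive scalar curvature conformal to the round metric on $S^N\setminus\Lambda$, where $\Lambda$ is a set of $n\ge3$ points, without assuming that any neck is small. For every $\Lambda$, one end may be made asymptotic to an arbitrary Delaunay solution, the cylinder included, while the ratios of the Pohozaev invariants of the other ends are also arbitrary. These data define a proper map of degree $\pm1$ from the moduli space onto an open $n$-cell. We also show that small admissible necksizes are attained by exactly two solutions, one of Schoen's type and one of Mazzeo and Pacard's, and that these lie in the same component of the moduli space.
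\end{abstract}

\section{Introduction and statement of the results}

In this paper we prove a global existence theorem for the singular Yamabe problem on $S^N$, $N\ge3$, with a finite singular set $\Lambda=\{x_1,\dots,x_n\}$, $n\ge3$. The problem asks for complete metrics on $S^N\setminus\Lambda$ which are conformal to the round metric and have scalar curvature $N(N-1)$. Choose stereographic coordinates with $\infty\notin\Lambda$, and set
\[
\nu=\frac{N-2}{2},\qquad p=\frac{N+2}{N-2},\qquad \kappa=\nu(\nu+1).
\]
The metric $u^{4/(N-2)}|dx|^2$ has the required properties precisely when $u$ is a positive solution of
\begin{equation}\label{eq}
\Delta u+\kappa u^p=0
\end{equation}
on $\R^N\setminus\Lambda$ which has a nonremovable singularity at each $x_i$ and is regular at infinity. The last condition means that the Kelvin transform of $u$ is smooth at the origin. The set of these solutions, with the topology of locally uniform convergence on $S^N\setminus\Lambda$, is the moduli space $\M$.

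The radial singular solutions of (\ref{eq}) are called Delaunay solutions. They are determined by a necksize $\varepsilon$ and a phase, and form an open disc $\D$ centred at the cylinder. In place of the necksize we use the Pohozaev invariant $\tau=\varepsilon^2-\varepsilon^{p+1}$. It increases with $\varepsilon$ and takes all values in $(0,\tau_c]$, where $\tau_c=\frac2N(\frac{N-2}N)^{\nu}$ is its value for the cylinder. By the theorem of Caffarelli, Gidas and Spruck \cite{CGS}, any $u\in\M$ is asymptotic at $x_i$ to a Delaunay solution, whose invariant we call $\tau_i$. Mazzeo, Pollack and Uhlenbeck \cite{MPU1} showed that $\M$ is locally a real analytic set of formal dimension $n$. One therefore expects to be able to prescribe $n$ of the asymptotic parameters, and it is natural to ask which values they can take.

To our knowledge, all earlier existence results are perturbative. Schoen \cite{S1} proved that $\M$ is nonempty, and Mazzeo and Pacard \cite{MP2} gave a second construction. In both, every necksize is small. The solutions of \cite{MPU2} may have large necksizes, but they are Delaunay metrics joined by small necks, and the singular points must be clustered in pairs. Byde \cite{B} adds a small end to a given solution, and Ratzkin \cite{R} joins two solutions along a long Delaunay segment. Recently gluing methods have been carried to general closed sets of dimension less than $\nu$ by Li and Zhang \cite{LZ}, and to isolated singularities on other manifolds by Chen and Ma \cite{CM}. These constructions take place near a degenerate configuration. Our main result has no small parameter.

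\begin{theorem}\label{th1}
Let $\Lambda$ be any set of $n\ge3$ points. Let $u_*$ be any Delaunay solution, and let $\tau_*\in(0,\tau_c]$ be its invariant.
\begin{itemize}
\item[(a)] For any positive numbers $q_2,\dots,q_n$, there is a solution $u\in\M$ which is asymptotic to $u_*$ at $x_1$ and for which $(\tau_2,\dots,\tau_n)$ is proportional to $(q_2,\dots,q_n)$.
\item[(b)] For any positive numbers $c_3,\dots,c_n$ with $c_3+\dots+c_n<\tau_*$, there is a solution $u\in\M$ which is asymptotic to $u_*$ at $x_1$ and has $\tau_j=c_j$ for $j=3,\dots,n$.
\end{itemize}
In each case the set of such solutions is compact, and its Leray--Schauder degree is $\pm1$.
\end{theorem}

The data in (a) range over the product of $\D$ with an open $(n-2)$-simplex. Thus $\M$ has a natural proper map of degree $\pm1$ onto an open $n$-cell. By (b), any two distinct necksizes occur together in a solution with three ends. The bound in (b) cannot be replaced by a larger multiple of $\tau_*$ (Remark~\ref{sharp}). The proof uses no earlier existence theorem, so it also gives another proof that $\M$ is nonempty.

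Degree theory was applied to the compact Yamabe problem by Schoen \cite{S2}. In the present setting compactness is lost exactly when a necksize tends to zero, cf.\ \cite{Po}. We control this by the following estimate.

\begin{theorem}\label{th2}
Every $u\in\M$ satisfies $\tau_i<\sum_{j\ne i}\tau_j$ for $i=1,\dots,n$.
\end{theorem}

The conservation laws of \cite{S1,KMPS} express the difference of the two sides as a sum of terms of unknown sign. We find the sign by showing that a Pohozaev integral over any round sphere is nonnegative. As an illustration, take $u_*$ to be the cylinder and all $q_j$ equal. For every $\Lambda$ we obtain a solution with one cylindrical end, all of whose other ends have $\tau_j>\tau_c/(n-1)$.

Mazzeo and Pacard observe in \cite{MP2} that their solutions differ from Schoen's and might lie in a different component of $\M$. Our methods also settle this, and show that the two constructions account for all solutions in their range. Let $\mathcal C$ be the cone of vectors $q\in(0,\infty)^n$ with $q_i<\sum_{j\ne i}q_j$ for all $i$.

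\begin{theorem}\label{th3}
Let $Q\subset\mathcal C$ be compact and connected. There is a $\lambda_0>0$ such that, for $q\in Q$ and $0<\lambda\le\lambda_0$, exactly two elements of $\M$ have $(\tau_1,\dots,\tau_n)=\lambda q$. As $\lambda\to0$, one of them converges to zero and the other to a round metric. All these solutions lie in one connected component of $\M$.
\end{theorem}

The first solution is the one built in \cite{MP2}. The second consists of strings of spheres attached to a central sphere, as in Schoen's construction.

For constant mean curvature surfaces in $\R^3$ there is a global result of a similar kind. Gro\ss e-Brauckmann, Kusner and Sullivan \cite{GKS} showed that the Alexandrov embedded surfaces of genus zero with three ends form a ball. Their proof uses conjugate minimal surfaces, which have no known counterpart here. Theorem~\ref{th1} plays the role of the existence half of their result, for any number of ends. We do not prove uniqueness for large necksizes, and we do not determine the exact range of $(\tau_1,\dots,\tau_n)$.

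The paper is organized as follows. In \S2 we recall the Delaunay solutions and the conservation laws, and in \S3 we prove Theorem~\ref{th2}. In \S\S4 and 5 we construct a family of solutions on the punctured ball, uniformly in the necksize, which contains every end of every element of $\M$. This allows us in \S6 to describe all of $\M$ by one equation of Leray--Schauder type. Its degree is computed in \S7 by deforming to a regime governed by the balancing conditions of \cite{MP2}. Theorem~\ref{th3} is proved in the last section.

\section{Delaunay type solutions}

We refer to \cite{MP2,KMPS} for the basic facts in this section. With $t=-\log|x|$, the function $|x|^{-\nu}v(t)$ solves (\ref{eq}) when
\[
\ddot v-\nu^2v+\kappa v^p=0 .
\]
The quantity $\tau=v^2-v^{p+1}-\nu^{-2}\dot v^2$ is then constant. The positive solutions with $\tau>0$ are periodic or constant, and satisfy $v<1$ and $|\dot v|<\nu v$. We label them by their Cauchy data,
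\[
v(0)=h+m,\qquad \dot v(0)=\nu(m-h),\qquad \zeta=(h,m),\qquad |\zeta|=h+m .
\]
Thus
\[
\tau(\zeta)=4hm-(h+m)^{p+1},\qquad \D=\{\zeta: h,m>0,\ \tau(\zeta)>0\}.
\]
We write $u_\zeta=|x|^{-\nu}v_\zeta(t)$. In the unit ball $B$ we have
\begin{equation}\label{bounds}
|\zeta|\le u_\zeta\le|\zeta|\,|x|^{2-N}.
\end{equation}
The nonzero points of $\del\D$ give $v=\cosh^{-\nu}(t-t_0)$, for which $u_\zeta$ is smooth and defines a round metric. If $\zeta=\ell(h,m)$ and $\ell\to0$, then $u_\zeta/\ell\to h+m|x|^{2-N}$ away from the origin.

The period is bounded above and below when $\tau$ stays away from zero, and it tends to infinity as $\tau\to0$. Integrating the energy relation shows that the integral of $v^{p-1}$ over one period remains bounded. Hence the function $A=(\nu+1)(\nu+2)v^{p-1}$ satisfies
\begin{equation}\label{intA}
\int_s^tA\le C+\vartheta(\tau)(t-s)\quad (s\le t),\qquad \lim_{\tau\to0}\vartheta(\tau)=0 .
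\end{equation}

For $a\in\R^N$ let $J_a=(1-2a\cdot x+|a|^2|x|^2)^{-1}$. The map $\Theta_a(x)=J_a\,(x-a|x|^2)$ is conformal with stretch factor $J_a$, so
\[
u_{\zeta,a}=J_a^\nu\,u_\zeta\circ\Theta_a=|x|^{-\nu}J_a^{\nu/2}\,v_\zeta\big(t-\tfrac12\log J_a\big)
\]
also solves (\ref{eq}). For $|a|\le1/4$ and $x\in B$,
\begin{equation}\label{expa}
u_{\zeta,a}=u_\zeta\big(1+(\nu-\dot v/v)\,a\cdot x+O(|a|^2|x|^2)\big),
\end{equation}
uniformly in $\zeta$. Korevaar, Mazzeo, Pacard and Schoen \cite[Theorem 1]{KMPS} proved that for any positive solution with a nonremovable isolated singularity at $0$ there are $\zeta\in\D$, $a\in\R^N$ and $\beta>1$ such that
\begin{equation}\label{kmps}
u=u_{\zeta,a}+O(|x|^{\beta-\nu}).
\end{equation}
The parameters are clearly unique. For $u\in\M$ we denote those at $x_i$ by $\zeta_i=(h_i,m_i)$ and $a_i$, so that $\tau_i=\tau(\zeta_i)$.

Let $X$ be a conformal Killing field, and put $\omega=\frac1N{\rm div}\,X$. For a closed hypersurface $\Gamma$ with exterior normal $\xi$, the Pohozaev integral is
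\[
\mathcal P(\Gamma,X)=\int_\Gamma\Big[(|\nabla u|^2-\nu^2u^{p+1})X\cdot\xi-2(X\cdot\nabla u+\nu\omega u)\del_\xi u+\nu u^2\del_\xi\omega\Big].
\]
By (\ref{eq}), it depends only on the homology class of $\Gamma$ in the regular set. It is a fixed multiple of the flux of the trace-free Ricci tensor contracted with $X$, and so is conformally invariant. Let $\nu^2|S^{N-1}|F_i(X)$ be its value on a small sphere about $x_i$. The following is the balancing formula of \cite[\S6]{KMPS}.

\begin{lemma}\label{balance}
We have $F_i(X)=\tau_i\big(\omega(x_i)+2a_i\cdot X(x_i)\big)$ and $\sum_iF_i(X)=0$.
\end{lemma}

\begin{proof}
Put $x_i=0$. For $u_\zeta$, rotational invariance shows that $F_i(X)$ is a multiple of $\omega(0)$, and the choice $X=x$ shows that the multiple is $\tau$. Pushing $X$ forward by $\Theta_a$ replaces $\omega(0)$ by $\omega(0)+X(0)\cdot\nabla\log J_a(0)$, and $\nabla\log J_a(0)=2a$. This gives the formula for $u_{\zeta,a}$. The remainder in (\ref{kmps}) contributes $O(r^{\beta-1})$ on the sphere of radius $r$, and hence nothing in the limit. The sum vanishes because the small spheres together bound a regular region of $S^N$.
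\end{proof}

\section{Pohozaev integrals over round spheres}

In this section we allow $\infty$ to belong to $\Lambda$. Let $u\in\M$, and let $D=B(y,R)$ be a ball whose boundary does not meet $\Lambda$. Put $r=|x-y|$, and let $u^*$ be the Kelvin transform of $u$ in $\del D$. Both $u$ and $u^*$ are positive supersolutions of (\ref{eq}) in $D$ in the sense of distributions, and they agree on $\del D$. We compare them with the minimal solution having these boundary values. The use of stability to prove its regularity goes back to Crandall and Rabinowitz \cite{CR}.

\begin{proposition}\label{flux}
There is a smooth positive solution $u_0$ of (\ref{eq}) on $\bar D$ with $u_0=u$ on $\del D$ and $u_0\le\min(u,u^*)$. Moreover,
\begin{equation}\label{fluxid}
\mathcal P(\del D,x-y)=R\int_{\del D}\del_r(u_0-u)\;\del_r(u_0-u^*),
\end{equation}
and both factors in the integrand are nonnegative.
\end{proposition}

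\begin{proof}
Let $\Psi_j(s)$ equal $\kappa s^p$ for $0\le s\le j$, and continue it by its tangent line for $s\ge j$. Monotone iteration, starting from the harmonic extension of $u|_{\del D}$, gives solutions of
\[
-\Delta w_j=\Psi_j(w_j)\ \mbox{ in }D,\qquad w_j=u\ \mbox{ on }\del D .
\]
They increase with $j$ and lie below $u$ and $u^*$. They belong to $C^2(\bar D)$, since $\Psi_j$ grows linearly. Their limit $u_0$ solves (\ref{eq}) weakly, and it remains to show that it is smooth.

This is clear if $u\equiv w_j$ for some $j$. Otherwise $u-w_j$ is positive, and by convexity
\[
-\Delta(u-w_j)\ge\Psi_j'(w_j)(u-w_j).
\]
The existence of a positive supersolution implies that $\int|\nabla\varphi|^2\ge\int\Psi_j'(w_j)\varphi^2$ for all $\varphi$ with compact support in $D$. Take $\varphi=\chi w_j$, where $\chi$ is a cutoff function equal to $1$ near $\Lambda\cap D$. Since
\[
\int|\nabla(\chi w_j)|^2=\int\chi^2w_j\Psi_j(w_j)+\int w_j^2|\nabla\chi|^2 ,
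\]
we get
\[
\kappa(p-1)\int\chi^2w_j\min(w_j,j)^p\le\int u^2|\nabla\chi|^2 .
\]
Hence $u_0\in L^{p+1}(D)$. The equation then gives $u_0\in H^1(D)$, and $u_0$ is smooth by Trudinger's regularity theorem \cite{T}.

Now set $\mathcal Bu=\del_ru+\nu u/R$, and let $\nabla_T$ be the tangential gradient. From the definition,
\[
\mathcal P(\del D,x-y)=R\int_{\del D}\Big[|\nabla_Tu|^2+\nu^2R^{-2}u^2-\nu^2u^{p+1}-(\mathcal Bu)^2\Big].
\]
The same integral for $u_0$ vanishes, and its first three terms are the same as for $u$. Therefore
\[
\mathcal P(\del D,x-y)=R\int_{\del D}\big[(\mathcal Bu_0)^2-(\mathcal Bu)^2\big].
\]
Since $\mathcal Bu^*=-\mathcal Bu$, this is (\ref{fluxid}). The factors are nonnegative because $u-u_0$ and $u^*-u_0$ are nonnegative in $D$ and vanish on $\del D$.
\end{proof}

As a first consequence we recover Schoen's convexity estimate \cite{S2,Po}, which is usually proved by Alexandrov reflection.

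\begin{corollary}\label{convex}
If $\bar D\cap\Lambda=\emptyset$, then $\del_r\log u>-\nu/R$ on $\del D$.
\end{corollary}

\begin{proof}
The left side of (\ref{fluxid}) is zero. The function $u^*-u_0$ is superharmonic and unbounded, so $\mathcal Bu_0+\mathcal Bu>0$ by the Hopf lemma. It follows that $\mathcal Bu=\mathcal Bu_0$, and then that $\mathcal Bu>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We treat $i=1$, and move $x_1$ to infinity. Lemma~\ref{balance}, applied to $X=x$, gives
\begin{equation}\label{virial}
\tau_1=\sum_{j\ge2}\tau_j+2\sum_{j\ge2}\tau_j\,a_j\cdot x_j .
\end{equation}
We must show that the last sum is negative. For a unit vector $\xi$ and $s\in\R$ put
\[
g_\xi(s)=2\sum_{j\ge2,\ x_j\cdot\xi<s}\tau_j\,a_j\cdot\xi .
\]
Suppose that the hyperplane $\{x\cdot\xi=s\}$ contains none of $x_2,\dots,x_n$. Let $D_R=B(y,R)$ with $y=(s-R)\xi$. As $R\to\infty$, these balls exhaust $\{x\cdot\xi<s\}$ and the fields $(x-y)/R$ converge to $\xi$. So
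\begin{equation}\label{limitflux}
\nu^2|S^{N-1}|\,g_\xi(s)=\lim_{R\to\infty}\int_{\del D_R}\del_r(u_0-u)\,\del_r(u_0-u^*)\ \ge0 .
\end{equation}
For large $s$, $g_\xi(s)$ is linear in $\xi$ and nonnegative, hence zero. We may therefore integrate in $s$ to obtain
\begin{equation}\label{intg}
-2\sum_{j\ge2}\tau_j(a_j\cdot\xi)(x_j\cdot\xi)=\int_\R g_\xi(s)\,ds\ \ge0 .
\end{equation}

We claim that this is strict when $x_2\cdot\xi<x_3\cdot\xi$. For all but finitely many $s$ between these two numbers, the mirror images $\bar x_2,\bar x_3$ of $x_2,x_3$ in the hyperplane do not belong to $\Lambda$. Fix such an $s$. Near $x_2$ we have $u_0\le u^*\le C$ for all large $R$, while $u$ tends to infinity at $x_2$. Hence $u-u_0\ge1$ on a fixed ball about $x_2$. In the same way, $u^*-u_0\ge1$ on a fixed ball about $\bar x_3$ for large $R$. Both functions are superharmonic, so each dominates a fixed multiple of a Green function of $D_R$, with pole at $x_2$ and $\bar x_3$ respectively. Consequently both factors in (\ref{limitflux}) are bounded below, independently of $R$, on the part of $\del D_R$ within distance $1$ of $s\xi$. Thus $g_\xi(s)>0$, which proves the claim.

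Summing (\ref{intg}) over an orthonormal basis containing such a vector $\xi$, and using (\ref{virial}), completes the proof.
\end{proof}

\section{The linearized operator on the unit ball}

We now study the operator $\Delta+V_\zeta$ on $B\setminus\{0\}$, where $V_\zeta=\kappa pu_\zeta^{p-1}=|x|^{-2}A$. As in \cite[\S6]{MP2}, we prescribe only the high spherical harmonics on $\del B$, and solve for the low ones from the origin outwards. Related estimates appear in \cite{B,SS} for small necksizes and in \cite{KMPS} for a fixed necksize. We need one which is uniform on all of $\D$.

Let $\Pi$ be the projection onto the spherical harmonics of degree at least two. It is bounded on $C(S^{N-1})$, and we write $\|\psi\|$ for the supremum norm there. If $\Pi\psi=\psi$, the harmonic extension $\mathcal H\psi$ satisfies $|\mathcal H\psi|\le C\|\psi\|\,|x|^2$. For continuous functions on $\bar B\setminus\{0\}$ put
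\[
\|w\|_\mu=\sup|x|^{-\mu}|w(x)| .
\]
With a small constant $\tau_0$ to be fixed below, we take
\[
\mu=\tfrac32\ \mbox{ if }\tau\le\tau_0\quad\mbox{(case S)},\qquad
\mu=\tfrac32-\nu\ \mbox{ if }\tau\ge\tau_0/2\quad\mbox{(case L)} .
\]
Either choice is allowed in the overlap. In both cases
\begin{equation}\label{weight}
|\zeta|\,|x|^\mu\le Cu_\zeta(x)\qquad\mbox{in }B .
\end{equation}
This follows from (\ref{bounds}) in case S, and from the lower bound on $v$ in case L.

\begin{proposition}\label{linear}
There are positive constants $\tau_0,\eta_0,C_0$, depending only on $N$ and with $C_0\eta_0\le1/2$, such that the following holds. Let $\zeta\in\D$ and suppose that $|x|^2|V-V_\zeta|\le\eta_0$. If $\|g\|_{\mu-2}<\infty$ and $\psi=\Pi\psi$ is continuous, then the problem
\[
\Delta w+Vw=g\ \mbox{ in }B\setminus\{0\},\qquad \Pi w=\psi\ \mbox{ on }\del B
\]
has a unique solution with $\|w\|_\mu<\infty$. It satisfies $\|w\|_\mu\le C_0(\|g\|_{\mu-2}+\|\psi\|)$.
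\end{proposition}

\begin{proof}
By a Neumann series it suffices to treat $V=V_\zeta$, and after subtracting $\mathcal H\psi$ we may assume that $\psi=0$. Put $W=|x|^\nu w$, $\tilde g=|x|^{\nu+2}g$ and $\delta=\nu+\mu$. On the half cylinder $t\ge0$ the equation reads
\[
\mathcal LW\equiv(\del_t^2+\Delta_{S^{N-1}}-\nu^2+A)W=\tilde g .
\]
We assume that $|\tilde g|\le e^{-\delta t}$ and seek $W$ with $|W|\le Ce^{-\delta t}$. On harmonics of degree $l$, the operator $\mathcal L$ acts as $\del_t^2-(\nu+l)^2+A$.

\medskip
{\bf Step 1: The degrees $l=0,1$.} We claim that the fundamental matrix from time $s$ to time $t$ has norm at most $Ce^{(\delta-1/4)|t-s|}$. Given this, variation of constants from $+\infty$ produces a solution bounded by $Ce^{-\delta t}$, and it is the only one with this rate of decay.

In case S, Gronwall's inequality gives the bound $C\exp\big((\nu+1)|t-s|+\nu^{-1}|\int_s^tA|\big)$. By (\ref{intA}) this suffices when $\tau_0$ is small.

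In case L, the equation for $l=1$ has the solutions $e^{\pm t}(\nu v\pm\dot v)$, whose Wronskian is $2\nu^2(\nu+1)\tau$ up to sign. For $l=0$ the solutions are trigonometric if $v$ is constant. Otherwise $\dot v$ is a periodic solution, so the monodromy matrix is unipotent, and it is bounded because the period is. We obtain the bound
\begin{equation}\label{lowL}
C(1+|t-s|)e^{|t-s|},
\end{equation}
where $C$ depends only on a lower bound for $\tau$. This proves the claim.

\medskip
{\bf Step 2: The degrees $l\ge2$.} Put $k=\nu+2$, so that $k\le k^2-A\le k^2$. The equation $\ddot y=(k^2-A)y$ has positive solutions $y_+$ and $y_-$ for which $z_\pm=\mp\dot y_\pm/y_\pm$ take values in $[\sqrt k,k]$. Hence its Green function on the line satisfies
\[
0<\mathcal G(t,s)\le Ce^{-\sqrt k\,|t-s|}.
\]
Note that $\sqrt k>3/2$, which is the value of $\delta$ in case L. In case S we need more. From $\dot z_+=z_+^2-k^2+A$ we get $k(k-z_+)\le A-\dot z_+$. Integrating and using (\ref{intA}), we find for small $\tau_0$ that
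\[
\mathcal G(t,s)\le C\,\frac{y_+(t)}{y_+(s)}\le Ce^{-(\nu+7/4)(t-s)}\qquad (t\ge s).
\]
In both cases, therefore, $\int_0^\infty\mathcal G(t,s)e^{-\delta s}\,ds\le Ce^{-\delta t}$.

The operator $-\mathcal L$ is coercive on the range of $\Pi$. So we can solve $\mathcal LW=\Pi\tilde g$ in this range on $[0,T]\times S^{N-1}$, with zero boundary values. The function $y(t)=\|W(t,\cdot)\|_{L^2}$ satisfies, in the weak sense,
\[
\ddot y-(k^2-A)y\ge-Ce^{-\delta t}.
\]
The maximum principle gives $y\le Ce^{-\delta t}$, and local elliptic estimates turn this into a pointwise bound. Now let $T\to\infty$. The same differential inequality shows that a decaying homogeneous solution which vanishes at $t=0$ is zero.
\end{proof}

\begin{lemma}\label{decay}
Suppose that $\Delta w+Vw=0$ near the origin, where $V-V_\zeta=O(|x|^{-1})$. If $w=O(|x|^{\beta-\nu})$ for some $\beta>1$, then $w=O(|x|^\mu)$.
\end{lemma}

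\begin{proof}
Dilating, we may work in $B$. Suppose that $W=O(e^{-\beta t})$ with $1<\beta<\delta$. Then $\mathcal LW=O(e^{-\beta't})$ with $\beta'=\min(\beta+1,\delta)$. Since $\zeta$ is fixed, (\ref{lowL}) is available in both cases. So the preceding proof gives existence and uniqueness for every decay rate in $(1,\delta]$, and hence $W=O(e^{-\beta't})$. After finitely many steps we reach the rate $\delta$.
\end{proof}

\section{The family of ends}

For positive functions $b_1,b_2$ let
\[
V[b_1,b_2]=\kappa p\int_0^1(sb_1+(1-s)b_2)^{p-1}ds ,
\]
so that $\kappa(b_1^p-b_2^p)=V[b_1,b_2](b_1-b_2)$. Call a function $b$ {\it close} to $u_\zeta$ if $|b-u_\zeta|\le\eta_1u_\zeta$. We fix $\eta_1$ so small that $V[b_1,b_2]$ satisfies the hypothesis of Proposition~\ref{linear} whenever $b_1$ and $b_2$ are close to $u_\zeta$. For a fixed Delaunay solution, a parametrization of the local solutions asymptotic to it is given in \cite{HHW}. The point of the next result is its uniformity.

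\begin{proposition}\label{ends}
There is an $\eta>0$, depending only on $N$, with the following property. Let $\zeta\in\D$, $|a|\le\eta$, $\psi=\Pi\psi$ and $\|\psi\|\le\eta|\zeta|$. Then (\ref{eq}) has a unique solution
\[
E(\zeta,a,\psi)=u_{\zeta,a}+w
\]
on $B\setminus\{0\}$ which is close to $u_\zeta$ and has $\Pi w=\psi$ on $\del B$ and $\|w\|_\mu<\infty$. Moreover:
\begin{itemize}
\item[(i)] $\|w\|_\mu\le2C_0\|\psi\|$;
\item[(ii)] $E$ depends continuously on $(\zeta,a,\psi)$, for uniform convergence on compact subsets of $\bar B\setminus\{0\}$;
\item[(iii)] if $(h,m)$ remains bounded and $\ell\to0$, then
\[
\ell^{-1}E(\ell(h,m),a,\ell\psi)-\big(m|x|^{2-N}+hJ_a^\nu+\mathcal H\psi\big)\longrightarrow0
\]
on compact subsets of $\bar B\setminus\{0\}$ and in $L^1(B)$, uniformly in the parameters.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $\|w\|_\mu\le2C_0\|\psi\|$. By (\ref{expa}) and (\ref{weight}), $u_{\zeta,a}+w$ is close to $u_\zeta$ when $\eta$ is small. Let $w'$ solve
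\[
\Delta w'+V_\zeta w'=V_\zeta w-\kappa\big((u_{\zeta,a}+w)^p-u_{\zeta,a}^p\big),\qquad\Pi w'=\psi\ \mbox{ on }\del B .
\]
By Proposition~\ref{linear}, the map $w\mapsto w'$ has Lipschitz constant at most $C_0\eta_0\le1/2$, and so preserves this ball. Its fixed point gives existence and (i). The difference of two solutions $E_1,E_2$ is annihilated by $\Delta+V[E_1,E_2]$, so Proposition~\ref{linear} also gives uniqueness. In particular the two choices of $\mu$ in the overlap lead to the same solution.

Along a sequence of parameters, the functions $w-\mathcal H\psi$ have locally bounded Laplacians. Their boundary values lie in a bounded set of a fixed finite dimensional space. Hence they are equicontinuous on compact subsets of $\bar B\setminus\{0\}$. If the parameters converge, then (i) and uniqueness identify every limit, which proves (ii).

In (iii) we are in case S. Apply the same argument to $\ell^{-1}w-\mathcal H\psi$. Any limit is harmonic and $O(|x|^{3/2})$, so it has no components of degree $0$ or $1$. Its other components vanish on $\del B$, so it is zero. Also, $\ell^{-1}u_{\zeta,a}-m|x|^{2-N}-hJ_a^\nu\to0$ by \S2. Convergence in $L^1$ follows from the upper bound in (\ref{bounds}).
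\end{proof}

We next show that every end of every element of $\M$ lies in this family. We return to coordinates with $\infty\notin\Lambda$, and put $\rho=\min_{i\ne j}|x_i-x_j|$ and $B_i=B(x_i,1)$. A dilation makes $\rho$ as large as we please, and only changes the phase of the solution $u_*$ in Theorem~\ref{th1}.

\begin{proposition}\label{apriori}
If $\rho$ is larger than a constant depending only on $N$, then every $u\in\M$ has the form $E(\zeta_i,a_i,\psi_i)(x-x_i)$ on $B_i$, where
\[
|a_i|+\frac{\|\psi_i\|}{|\zeta_i|}\le\frac{C}{\rho}
\]
and $C$ depends only on $N$.
\end{proposition}

\begin{proof}
Put $x_i=0$ and drop the index. Let $0<|x|\le1$, and let $\xi$ be a unit vector orthogonal to $x$. The two closed balls of radius $\rho/4$ centred at $x\pm\rho\xi/4$ do not meet $\Lambda$. Corollary~\ref{convex} gives
\begin{equation}\label{tangential}
|\del_\xi\log u(x)|\le4\nu/\rho .
\end{equation}
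Along a sequence of radii tending to zero at which $\dot v=0$, (\ref{expa}) and (\ref{kmps}) give $u(x)/u(-x)=1+2\nu\,a\cdot x+o(|x|)$. Comparing with (\ref{tangential}), we get $|a|\le C/\rho$. In particular $u_{\zeta,a}$ is close to $u_\zeta$.

The function $w=u-u_{\zeta,a}$ is annihilated by $\Delta+V[u,u_{\zeta,a}]$, so $w=O(|x|^\mu)$ by Lemma~\ref{decay}. Let $r\in(0,1]$ be the largest radius such that $u$ is close to $u_\zeta$ in $B(0,r)$. By (\ref{tangential}) and (\ref{expa}), the oscillations of $u$ and $u_{\zeta,a}$ on $\{|x|=r\}$ are at most $C\rho^{-1}u_\zeta(r)$. Since $\Pi$ annihilates constants,
\[
\sup_{|x|=r}|\Pi w|\le C\rho^{-1}u_\zeta(r).
\]
Dilating $B(0,r)$ to $B$ changes only the phase of $u_\zeta$. Hence Proposition~\ref{linear} and (\ref{weight}) give
\[
|w(x)|\le C\rho^{-1}(|x|/r)^\mu u_\zeta(r)\le C\rho^{-1}u_\zeta(x)\qquad(|x|\le r).
\]
Thus $|u-u_\zeta|\le\frac12\eta_1u_\zeta$ in $B(0,r)$ when $\rho$ is large, and this forces $r=1$. The bound on $\psi=\Pi w|_{\del B}$ follows, and $u=E(\zeta,a,\psi)$ by uniqueness.
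\end{proof}

From now on $\rho$ is fixed so large that $C/\rho<\eta/2$, both here and in the similar estimate of \S7.

Corollary~\ref{convex} also bounds $|\nabla\log u|$ on compact subsets of $\R^N\setminus\Lambda$, independently of $u$. By conformal invariance there is a corresponding bound near infinity. Since $u$ is comparable to $|\zeta_i|$ on $\del B_i$, we obtain a uniform Harnack inequality: for each compact $K\subset S^N\setminus\Lambda$, all $u\in\M$ and all $i$,
\begin{equation}\label{harnack}
C_K^{-1}|\zeta_i|\le(1+|x|^2)^\nu u\le C_K|\zeta_i|\qquad\mbox{on }K .
\end{equation}

\section{The nonlinear problem}

Let $\Omega=S^N\setminus\bigcup_iB_i$. Let $C(\Omega)$ be the Banach space of functions $f$ such that $(1+|x|^2)^\nu f$ is continuous on $\Omega$, including at infinity. We consider triples $(f,\bar\zeta,\bar a)$, with $f\in C(\Omega)$, $\bar\zeta=(\zeta_1,\dots,\zeta_n)$ and $\bar a=(a_1,\dots,a_n)$. Functions attached to the $i^{\rm th}$ end are understood to be translated to $B_i$. Put
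\[
\psi_i=\Pi(f-u_{\zeta_i,a_i})\big|_{\del B_i}.
\]
Let $\mathcal O$ be the open set of triples such that $(1+|x|^2)^\nu f>0$ on $\Omega$ and, for each $i$,
\[
\zeta_i\in\D,\qquad |a_i|<\eta,\qquad\|\psi_i\|<\eta|\zeta_i| .
\]
For such a triple, let $\tilde u$ equal $f$ on $\Omega$ and $E_i=E(\zeta_i,a_i,\psi_i)$ on $B_i$. Let $K$ be the Newtonian potential of $\kappa\tilde u^p$, and define
\[
\Phi(f,\bar\zeta,\bar a)=\Big(f-K|_\Omega,\ \big((1-\Pi)(E_i-f)|_{\del B_i}\big)_{i=1}^n\Big)\ \in\ C(\Omega)\times\R^{n(N+1)} .
\]

\begin{proposition}\label{zeros}
The map $\Phi$ is continuous, and $(f,\bar\zeta,\bar a)\mapsto K|_\Omega$ is compact on bounded subsets of $\mathcal O$. The map $(f,\bar\zeta,\bar a)\mapsto\tilde u$ is a homeomorphism from $\Phi^{-1}(0)$ onto $\M$. For each $\alpha>0$, the zeros with $\tau(\zeta_i)\ge\alpha$ for all $i$ form a compact set.
\end{proposition}

\begin{proof}
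The function $\tilde u^p$ is $O(|x-x_i|^{-\nu-2})$ near $x_i$, which is integrable. It is bounded away from $\Lambda$ and is $O(|x|^{-N-2})$ at infinity. Hence $(1+|x|^2)^\nu K$ is bounded in $C^1$ on a neighbourhood of $\Omega$ in $S^N$. This gives compactness. Continuity follows from Proposition~\ref{ends}(ii) and dominated convergence.

Since $E_i=O(|x-x_i|^{-\nu})$, it solves (\ref{eq}) in the sense of distributions across $x_i$. So $K-E_i$ is harmonic in $B_i$. At a zero of $\Phi$, its boundary value is $f-E_i$. The low harmonics of $f-E_i$ vanish by the second component of $\Phi$, and the high ones by the choice of $\psi_i$. Therefore $\tilde u=K$ everywhere, and $\tilde u$ is an element of $\M$ with parameters $\zeta_i,a_i$. Conversely, every $u\in\M$ is the Newtonian potential of $\kappa u^p$, and so arises from a zero of $\Phi$ by Proposition~\ref{apriori}.

Consider a sequence of zeros with all $\tau_i\ge\alpha$. The $\zeta_i$ remain in a compact subset of $\D$, and $|a_i|$ and $\|\psi_i\|/|\zeta_i|$ are at most $\eta/2$. By (\ref{harnack}) and elliptic estimates, a subsequence converges to a point of $\mathcal O$. This proves the last assertion. Finally, the $\tau_i$ are continuous on $\M$, being integrals over fixed spheres. So the same compactness shows that our continuous bijection has a continuous inverse.
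\end{proof}

Whenever we add as many scalar equations as are needed to make the system square, we obtain a locally compact perturbation of the identity on an open subset of a Banach space. If its zero set is compact, it has a Leray--Schauder degree. This degree is invariant under homotopies whose total zero set is compact \cite{GD}.

\section{Computation of the degree}

We first describe $\Phi$ near the zero function. Put $G_i=|x-x_i|^{2-N}$ and $G_{ij}=G_j(x_i)$, and define
\begin{align*}
\Phi_\ell(f,\bar\zeta,\bar a)&=\ell^{-1}\Phi(\ell f,\ell\bar\zeta,\bar a),\\
\Phi_0(f,\bar\zeta,\bar a)&=\Big(f-\sum_im_iG_i,\ \big((1-\Pi)(m_iG_i+h_iJ_{a_i}^\nu-f)|_{\del B_i}\big)_{i=1}^n\Big).
\end{align*}
The function $J_a^\nu$ is harmonic in $B$, with value $1$ and gradient $2\nu a$ at the origin. The low harmonics of a harmonic function on a sphere are determined by, and determine, its value and gradient at the centre. So, writing $H_i=\sum_{j\ne i}m_jG_j$, the equation $\Phi_0=0$ says that
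\begin{equation}\label{model}
f=\sum_im_iG_i,\qquad h_i=H_i(x_i),\qquad 2\nu h_ia_i=\nabla H_i(x_i).
\end{equation}
These are the balancing conditions of \cite[\S3]{MP2}. For each $\bar m\in(0,\infty)^n$ they determine $f$, the $h_i$ and the $a_i$, and the derivative of $\Phi_0$ in these variables is invertible. Since $|\nabla\log H_i|\le C/\rho$ on $B_i$, these zeros have $|a_i|+\|\Pi(H_i-h_iJ_{a_i}^\nu)\|/h_i\le C/\rho$. Hence each has a neighbourhood on which $\Phi_\ell$ is defined for all small $\ell$.

At such a zero, $4h_im_i$ equals
\[
T_i(\bar m)=4m_i\sum_{j\ne i}G_{ij}m_j .
\]
In the variables $y_i=\log m_i$, the map $T$ is the gradient of
\[
\mathcal W(y)=4\sum_{i<j}G_{ij}e^{y_i+y_j}.
\]
The Hessian of $\mathcal W$ is the form
\begin{equation}\label{hess}
4\sum_{i<j}G_{ij}m_im_j(\dot y_i+\dot y_j)^2 .
\end{equation}
As was noticed in \cite[\S7]{MP2}, a form of this type is positive definite when $n\ge3$.

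\begin{lemma}\label{small}
(i) As $\ell\to0$, $\Phi_\ell\to\Phi_0$ uniformly near any zero of $\Phi_0$ with all $m_i>0$.

(ii) Let $u^k\in\M$ and $\ell_k\to0$, and suppose that $|\zeta_1^k|/\ell_k$ is bounded above and below. Along a subsequence, $(u^k/\ell_k,\bar\zeta^k/\ell_k,\bar a^k)$ converges to a solution of (\ref{model}), in which the $m_i$ are nonnegative and not all zero. Moreover $\tau_i^k/\ell_k^2\to T_i(\bar m)$.
\end{lemma}

\begin{proof}
For (i), the second component converges by Proposition~\ref{ends}(iii). For the first, split $\kappa\tilde u^p$ using cutoff functions $\chi_i$ which equal $1$ near $x_i$ and are supported in $B(x_i,1/2)$. The part away from the $x_i$ contributes $O(\ell^{p-1})$ to $K/\ell$. The remaining parts are $-\chi_i\Delta E_i$. After integrating by parts, the $L^1$ convergence in Proposition~\ref{ends}(iii) shows that their contributions converge to $m_iG_i$ in $C(\Omega)$.

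For (ii), (\ref{harnack}) shows that $u^k/\ell_k$ subconverges to a positive harmonic function $f$ on $\R^N\setminus\Lambda$ which is regular at infinity. The $\zeta_i^k/\ell_k$ and $a_i^k$ are bounded. By Propositions~\ref{ends} and~\ref{apriori},
\[
f=m_iG_i+h_iJ_{a_i}^\nu+O(|x-x_i|^{3/2})
\]
near $x_i$, and this gives (\ref{model}). The last assertion follows from the formula for $\tau(\zeta)$.
\end{proof}

We prove both parts of Theorem~\ref{th1} at once. Let $\zeta_*\in\D$, and let $\gamma=(\gamma_2,\dots,\gamma_n)$ be a continuous map from $(0,\infty)$ to $(0,\infty)^{n-1}$. Call the pair $(\zeta_*,\gamma)$ {\it admissible} if
\[
\limsup_{\sigma\to0}\sum_j\gamma_j(\sigma)<\tau(\zeta_*)\qquad\mbox{and}\qquad\lim_{\sigma\to\infty}\sum_j\gamma_j(\sigma)=\infty .
\]
On $\mathcal O\times(0,\infty)$ we consider the system
\begin{equation}\label{system}
\Phi(f,\bar\zeta,\bar a)=0,\qquad\zeta_1=\zeta_*,\qquad\tau(\zeta_j)=\gamma_j(\sigma)\quad(j=2,\dots,n).
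\end{equation}
Apart from $f$ and its equation, there are $n(N+2)+1$ scalar unknowns and the same number of equations.

\begin{proposition}\label{degree}
For every admissible pair, the solutions of (\ref{system}) form a compact set, and the degree of the system is $\pm1$.
\end{proposition}

\begin{proof}
{\bf Step 1: The degree does not depend on the pair.} Given two admissible pairs, join their first entries by a path $\zeta_*^s$ in $\D$, $0\le s\le1$, and set
\[
\gamma^s=\tau(\zeta_*^s)\left((1-s)\frac{\gamma^0}{\tau(\zeta_*^0)}+s\,\frac{\gamma^1}{\tau(\zeta_*^1)}\right).
\]
These pairs are admissible, uniformly in $s$. By Theorem~\ref{th2}, any solution of the corresponding system satisfies
\[
\tau(\zeta_*^s)<\sum_j\gamma_j^s(\sigma)\le(n-1)\tau_c .
\]
So $\sigma$ stays in a compact subset of $(0,\infty)$, and all the $\tau_i$ are bounded below. By Proposition~\ref{zeros}, the total zero set of the homotopy is compact.

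\medskip
{\bf Step 2: A model problem.} Define
\[
\hat\zeta=\Big(\sum_{j\ge2}G_{1j},\,1\Big),\qquad\hat\gamma_j(\sigma)=T_j(1,\sigma,\dots,\sigma).
\]
For $\bar m\in(0,\infty)^n$ and $\sigma>0$, consider the system
\begin{equation}\label{system0}
\Phi_0=0,\qquad\zeta_1=\hat\zeta,\qquad4h_jm_j=\hat\gamma_j(\sigma)\quad(j=2,\dots,n).
\end{equation}
The second equation gives $m_1=1$. The restriction of $\mathcal W$ to $\{y_1=0\}$ has positive definite Hessian, so its gradient is injective with invertible derivative. Hence the last equations force $m_2=\dots=m_n=\sigma$. Then $h_1=\sigma\sum_{j\ge2}G_{1j}$, so that $\sigma=1$. Thus (\ref{system0}) has exactly one solution. The same argument applied to the linearized system shows that this solution is nondegenerate, so its index is $\pm1$.

\medskip
{\bf Step 3: Comparison with the model.} For small $\ell$, the pair $(\ell\hat\zeta,\ell^2\hat\gamma)$ is admissible. After rescaling, (\ref{system}) for this pair becomes
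\[
\Phi_\ell=0,\qquad\zeta_1=\hat\zeta,\qquad\ell^{-2}\tau(\ell\zeta_j)=\hat\gamma_j(\sigma).
\]
Take any sequence of solutions with $\ell\to0$, and apply Lemma~\ref{small}(ii). The sum $\sum_j\hat\gamma_j(\sigma)$ is bounded above by that lemma, and bounded below by Theorem~\ref{th2}. So $\sigma$ subconverges in $(0,\infty)$. In the limit $T_j(\bar m)=\hat\gamma_j(\sigma)>0$, so every $m_j$ is positive, and the limit is the solution of (\ref{system0}).

It follows that for small $\ell$ all solutions lie in a fixed small ball about this point. On that ball the system converges uniformly to (\ref{system0}), by Lemma~\ref{small}(i). Its degree is therefore $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $u_*=u_{\zeta_*}$, and apply Proposition~\ref{degree}. For (a) take $\gamma_j(\sigma)=\sigma q_j$. For (b) take $\gamma_2(\sigma)=\sigma$ and $\gamma_j(\sigma)=c_j$ for $j\ge3$.
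\end{proof}

The map described after Theorem~\ref{th1} is proper, by Theorem~\ref{th2} and Proposition~\ref{zeros}.

\begin{remark}\label{sharp}
Take $\zeta_*=\ell(\theta,1)$ and let $\ell\to0$. Any limit in Lemma~\ref{small}(ii) has $m_1=1$ and $\sum_{j\ge2}G_{1j}m_j=\theta$. Hence $T_1=4\theta$ and $\sum_{j\ge2}T_j=4\theta+O(\theta^2)$. Given $\alpha>0$, choose $\theta$ and then $\ell$ small. Every solution asymptotic to $u_{\zeta_*}$ at $x_1$ then has $\sum_{j\ge2}\tau_j<(1+\alpha)\tau_1$. So the constant in Theorem~\ref{th1}(b) is sharp.
\end{remark}

\section{Solutions with small necksizes}

We finally prove Theorem~\ref{th3}. In the first two steps we consider sequences of solutions with $(\tau_1,\dots,\tau_n)=\lambda q$, where $\lambda\to0$ and $q$ converges in $Q$. We pass to subsequences freely, omit the index of the sequence, and denote limits of parameters by the same letters.

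\medskip
{\bf Step 1: There are two possible limits.} Suppose first that $|\zeta_1|\to0$, and apply Lemma~\ref{small}(ii) with $\ell=|\zeta_1|$. If only one of the limiting $m_i$ is nonzero, say $m_k$, then (\ref{model}) gives
\[
a_j\to\frac{x_k-x_j}{|x_k-x_j|^2}\qquad(j\ne k).
\]
Lemma~\ref{balance} with $X=x-x_k$ then yields $q_k=\sum_{j\ne k}q_j$, which is excluded. So $T(\bar m)\ne0$, and $\ell^2$ is comparable to $\lambda$. We may therefore take $\ell=\sqrt\lambda$ instead, and we find that
\[
u/\ell\to\sum_im_iG_i,\qquad T(\bar m)=q .
\]
Every $m_i$ is then positive, and $\bar m$ is determined by $q$ because $\mathcal W$ is strictly convex. We say that such a sequence is of type I.

Suppose next that $|\zeta_1|$ is bounded below, and put $\ell=1$. By (\ref{harnack}), $u$ converges to a positive solution $U$, and each $\zeta_i$ converges to a nonzero point of $\del\D$. By Proposition~\ref{ends}(i),
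\[
U=u_{\zeta_i,a_i}+O(|x-x_i|^{3/2}),
\]
where the first term is now smooth. Hence $U$ is smooth on $S^N$, and so defines a round metric \cite{CGS}. Its value at $x_i$ determines the limit $\zeta_i$, and $2\nu a_i=\nabla\log U(x_i)$. In the limit, Lemma~\ref{balance} becomes
\begin{equation}\label{bary}
\sum_iq_i\,\frac{X\cdot\nabla U+\nu\omega U}{U}(x_i)=0\qquad\mbox{for all }X .
\end{equation}
The round metrics in the conformal class form a copy of hyperbolic space $\mathbb H^{N+1}$, on which $-\nu^{-1}\log U(x_i)$ is a Busemann function $b_i$ for the point $x_i$. Equation (\ref{bary}) says that $U$ is a critical point of $\sum q_ib_i$, that is, a conformal barycentre in the sense of \cite{DE}. This function is strictly convex, since $n\ge3$. So $U$ is determined by $q$. We say that such a sequence is of type II.

It follows that for small $\lambda$ every solution has one of two well defined types, according as $|\zeta_1|\le C\sqrt\lambda$ or $|\zeta_1|\ge1/C$.

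\medskip
{\bf Step 2: There is at most one solution of each type.} Otherwise there are two sequences $u\ne u'$ of the same type, with the same invariants $\lambda q$. By Step 1, their rescaled parameters have the same limits. The points $\zeta_i/\ell$ and $\zeta_i'/\ell$ lie on the same level curve of $\ell^{-2}\tau(\ell\,\cdot)$, and they converge to a point at which the limit of this function has nonzero gradient. Hence
\[
v_{\zeta_i'}(t)=v_{\zeta_i}(t+s_i),\qquad s_i\to0 .
\]
Put
\[
d=\ell^{-1}\|u'-u\|_{C(\Omega)}+\sum_i\big(|s_i|+|a_i'-a_i|\big),
\]
so that $d>0$ and $d\to0$.

Consider one end, and write $u=b+w$ and $u'=b'+w'$ there, where $b=u_{\zeta_i,a_i}$ and $b'=u_{\zeta_i',a_i'}$. Since $|\dot v|\le\nu v$, we have $|b'-b|\le Cd\,b$. Consequently $\|\psi_i'-\psi_i\|\le Cd\ell$, and
\[
\big|(\Delta+V[b+w',b+w])(w'-w)\big|\le Cb^{p-2}|b'-b|\,|w'|\le Cd\,|x-x_i|^{-2}|w'| .
\]
Proposition~\ref{linear}, in case S, gives $\|w'-w\|_{3/2}\le Cd\ell$.

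Therefore $(u'-u)/(d\ell)$ converges, locally uniformly on $S^N\setminus\Lambda$, to a function $\phi$. Let $\dot s_i$ and $\dot a_i$ be the limits of $s_i/d$ and $(a_i'-a_i)/d$. By the choice of $d$, the quantities $\phi,\dot s_i,\dot a_i$ do not all vanish. Near $x_i$, $\phi$ equals the derivative of the limit of $b/\ell$ in the direction $(\dot s_i,\dot a_i)$, up to an error $O(|x-x_i|^{3/2})$.

In type I, the limit of $b/\ell$ varies in the family $m_ie^{\nu s}G_i+h_ie^{-\nu s}J_a^\nu$. Since $\phi$ is harmonic, $\phi=\nu\sum_i\dot s_im_iG_i$. Comparing constant terms at $x_i$, and using $h_i=\sum_{j\ne i}G_{ij}m_j$, we get
\[
\sum_{j\ne i}G_{ij}m_j(\dot s_i+\dot s_j)=0 .
\]
Multiply by $m_i\dot s_i$ and sum. Since (\ref{hess}) is positive definite, all $\dot s_i$ vanish. Then $\phi=0$, and comparing linear terms gives $\dot a_i=0$. This is a contradiction.

In type II, $\phi$ is bounded near $\Lambda$ and solves the linearized equation at $U$. So $\varphi=\phi/U$ is smooth, and is either zero or a first eigenfunction of the round metric defined by $U$. The expansion at $x_i$ gives
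\[
\varphi(x_i)=-\nu\dot s_i,\qquad\nabla\varphi(x_i)=2\nu\dot a_i .
\]
Subtracting the balancing formulas for $u$ and $u'$ and passing to the limit, we find that $\sum_iq_i\,X(x_i)\cdot\nabla\varphi(x_i)=0$ for every conformal Killing field $X$. Take $X$ to be the gradient of $\varphi$ in the round metric. It follows that this gradient vanishes at every $x_i$. A nonzero first eigenfunction has only two critical points, so $\varphi=0$. Again all the quantities vanish, which is a contradiction.

\medskip
{\bf Step 3: Both solutions exist and are connected.} We claim that the convex function $\mathcal W(y)-\sum_iq_iy_i$ tends to infinity along every ray $\R_+\dot y$. This is clear if some $\dot y_i+\dot y_j$ is positive, or if no $\dot y_i$ is. In the remaining case some $\dot y_k>0$ and $\dot y_j\le-\dot y_k$ for $j\ne k$, so that
\[
\sum_iq_i\dot y_i\le\dot y_k\Big(q_k-\sum_{j\ne k}q_j\Big)<0 .
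\]
This proves the claim. Hence $T(\bar m)=q$ has a solution, which is nondegenerate by (\ref{hess}).

Now consider the square system
\begin{equation}\label{ray}
\Phi=0,\qquad\tau(\zeta_i)=\lambda q_i\quad(i=1,\dots,n).
\end{equation}
By Lemma~\ref{small}(i) with $\ell=\sqrt\lambda$, it has a solution $u^{\rm I}$ of type I for all small $\lambda$, uniformly for $q\in Q$. By Step 2 this solution is unique, and its index is $\pm1$.

Fix such a $\lambda$, and let $Z$ be the set of solutions of (\ref{ray}) for all parameter values $\lambda'\ge\lambda$. It is compact by Proposition~\ref{zeros}, because there are no solutions once $\lambda'q_1>\tau_c$. At the level $\lambda$ it has at most two points. Suppose that the component of $u^{\rm I}$ in $Z$ contained no other point at this level. Then some open and closed subset of $Z$ would meet this level only in $u^{\rm I}$. The degree of (\ref{ray}) on an isolating neighbourhood of that subset would be $\pm1$ at $\lambda$ and zero for large $\lambda'$, which is impossible. So a second solution exists. It is of type II, and lies in the same component of $\M$ as $u^{\rm I}$.

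Finally, uniqueness and compactness show that $u^{\rm I}$ depends continuously on $(\lambda,q)$ in the connected set $(0,\lambda_0]\times Q$. All these solutions therefore lie in one component, and Theorem~\ref{th3} is proved. \hfill$\Box$

\end{document}
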